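\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{asser}[theorem]{Assertion}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\osc}{osc}

\title[Stirring and voter dynamics at critical strength]{A stirring dynamics perturbed by a voter model of critical strength: Wright--Fisher noise and renormalized diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the density of a gradient stirring dynamics, perturbed by a voter model of critical strength, converges in dimension one to a quasilinear heat equation with Wright--Fisher noise, for which we establish uniqueness in law. In dimension two it converges to a non-linear heat equation whose diffusivity is renormalized by the noise.
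\end{abstract}

\maketitle

\section{Introduction}

The scaling limits of voter models are well understood when the spatial motion is linear. In dimension one the limit is the heat equation with Wright--Fisher noise, as shown by Mueller and Tribe \cite{MT} (see \cite{DF,GY} for other microscopic models). In dimension two, Cox and Griffeath \cite{CG} proved that a single Wright--Fisher diffusion describes the densities on all intermediate scales.

Jara and Landim \cite{JL} took for the spatial motion a gradient exclusion process. The diffusivity then depends on the density, and duality is lost. On a torus of side $n$ and dimension $d\le3$, they derived the linear stochastic heat equation for voter rates $a_n\le\sqrt{\log n}$. Their motivation was to obtain non-linear equations driven by the noise of the particle system. Their proof uses the entropy method of \cite{JM}, recently developed further by Landim and Sethuraman \cite{LS}, which needs the state to stay close to a product measure with a deterministic profile.

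In this article we raise the voter rate until the state is no longer close to such a measure, and we identify the limit. This happens for $a_n$ of order $n$ in dimension one, and of order $n^2/\log n$ in dimension two.

In dimension one the limit is a quasilinear equation with a degenerate square-root noise, and the obstacle is uniqueness. For the linear Laplacian, uniqueness is known for H\"older noise coefficients of exponent above $3/4$ \cite{MP}, and in law for non-degenerate H\"older coefficients \cite{Han}. Wright--Fisher noise has been treated by duality \cite{Sh,AT,BMS}; see also \cite{KT}. Very recently, Li, Xiong and Yang \cite{LXY} proved uniqueness in law for density-dependent branching noise, by comparison bounds and short-time semigroup estimates. For non-linear diffusion, Dareiotis, Gerencs\'er and Gess \cite{DGG} proved existence, and uniqueness under a condition which excludes square roots. We prove uniqueness in law for non-linear diffusion and any noise whose variance is a $C^2$ function vanishing at $0$ and $1$.

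In dimension two the noise disappears from the macroscopic equation but changes its diffusivity, and local equilibrium fails. The new diffusivity is obtained by running a system of two parabolic equations, in which time is the logarithm of the length scale. The closest results we know are those of Dunlap and Gu \cite{DG} and of Dunlap and Graham \cite{DGr} on the semilinear stochastic heat equation, where only the noise coefficient is renormalized.

Several tools are borrowed. Differentiating a degenerate backward equation and applying the maximum principle goes back to Ethier \cite{Et}. The H\"older estimate follows Otto and Weber \cite{OW}. Quadratic functionals were used in place of the two-blocks estimate by Varadhan \cite{Va}. In dimension two we also use the perturbation argument of Meyers \cite{Me}, and a smallness argument familiar from quadratic backward equations \cite{Te}.

\section{Notation and results}

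Let $d=1$ or $2$, $\bb T^d_n=(\bb Z/n\bb Z)^d$ and $\Omega_n=\{0,1\}^{\bb T^d_n}$. The flip at $x$, the exchange of $x$ and $y$, and the translation by $x$ are denoted by $\sigma^x$, $\sigma^{x,y}$ and $\tau_x$. For a cylinder function $f$, let $\tilde f(\rho)$ be its mean under the Bernoulli product measure of density $\rho$. Put $\chi(\rho)=\rho(1-\rho)$.

We study the model of \cite{JL}. It is the Markov chain $\eta^n(t)$ with generator $L_n=n^2L^S_n+a_nL^V_n$, where
\begin{gather*}
L^S_nf=\sum_{x}\sum_{j=1}^d c_j(\tau_x\eta)\,[f(\sigma^{x,x+e_j}\eta)-f(\eta)]\;,\\
L^V_nf=\sum_x g(\tau_x\eta)\,[f(\sigma^x\eta)-f(\eta)]\;,\qquad g(\eta)=\sum_{|e|=1}(\eta_e-\eta_0)^2\;.
\end{gather*}
Note that $\tilde g=4d\chi$. The $c_j$ are strictly positive cylinder functions which do not depend on $\eta_0,\eta_{e_j}$. They satisfy the gradient condition
\begin{equation}\label{grad}
c_j(\eta)\,[\eta_{e_j}-\eta_0]=\sum_{k=1}^d\{\tau_{e_k}h_{jk}-h_{jk}\}
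\end{equation}
for cylinder functions $h_{jk}$, which we choose to vanish on the empty configuration. In dimension $2$ we also assume that $\tilde c_1=\tilde c_2$.

Multiplying \eqref{grad} by $\sum_xx_k(\eta_x-\rho)$ and taking expectations gives $\tilde h'_{jk}=\delta_{jk}\tilde c_j$. Hence $\tilde h_{jk}=\delta_{jk}\Phi$, where $\Phi(\rho)=\int_0^\rho\tilde c_1$. Put $h=h_{11}$, and let $0<\lambda\le\Lambda$ be the extreme values of $\Phi'$ on $[0,1]$. For example, $c_j=1+b(\eta_{-e_j}+\eta_{2e_j})$, $b>-1/2$, gives $\Phi(\rho)=\rho+b\rho^2$.

Let $\mc U$ be the compact space of measurable functions $\bb T^d\to[0,1]$, endowed with the weak topology. Let $\pi^n_t\in\mc U$ be the step function equal to $\eta^n_x(t)$ on the cube $x/n+[0,1/n)^d$. We fix $T>0$, and assume only that $\pi^n_0$ converges in probability to some $\rho_0\in\mc U$.

\subsection{Dimension one}

Consider on $\bb T$ the equation
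\begin{equation}\label{spde}
\partial_tu=\partial_x^2\Phi(u)+\sqrt{\mf a(u)}\;\xi\;,
\end{equation}
where $\xi$ is a space-time white noise. A \emph{solution} starting from $u_0\in\mc U$ is a probability measure on $C(\bb R_+,\mc U)$ under which the path starts at $u_0$ and, for all $F\in C^\infty(\bb T)$,
\begin{equation*}
M_t(F)=\<u_t,F\>-\<u_0,F\>-\int_0^t\<\Phi(u_s),F''\>\,ds
\end{equation*}
is a martingale with quadratic variation $\int_0^t\<\mf a(u_s),F^2\>\,ds$.

\begin{theorem}\label{t1}
Let $\Phi,\mf a$ be any functions in $C^2([0,1])$ such that $\Phi'>0$, $\mf a\ge0$ and $\mf a(0)=\mf a(1)=0$. For each $u_0\in\mc U$, equation \eqref{spde} has at most one solution. Solutions are continuous on $(0,\infty)\times\bb T$. If $u,u'$ are solutions and $\Psi:\mc U\to\bb R$ is $1$-Lipschitz for the $L^1$ norm, then
\begin{equation}\label{contr}
|E\Psi(u_t)-E\Psi(u'_t)|\le\|u_0-u_0'\|_{L^1}\;.
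\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Suppose that $d=1$ and $a_n/n\to\theta\in[0,\infty)$. Then $\pi^n$ converges in law in $D([0,T],\mc U)$ to the solution of
\begin{equation*}
\partial_tu=\partial_x^2\Phi(u)+\sqrt{4\theta\,u(1-u)}\;\xi\;,\qquad u_0=\rho_0\;.
\end{equation*}
\end{theorem}

\subsection{Dimension two}

Fix $\theta\ge0$ and put $\vartheta=\theta/\pi$. Consider the following system for two functions $\Phi_s,\chi_s$ of $z\in[0,1]$:
\begin{equation}\label{flow}
\partial_s\Phi_s=\mc A_s\Phi_s\;,\qquad\partial_s\chi_s=\mc A_s\chi_s\;,\qquad
\mc A_s=\vartheta\,\frac{\chi_s(z)}{\Phi'_s(z)}\,\partial_z^2\;,
\end{equation}
with $\Phi_0=\Phi$, $\chi_0=\chi$ and $\chi_s(0)=\chi_s(1)=0$.

\begin{proposition}\label{p1}
The system \eqref{flow} has a unique solution in $C^\infty([0,1]^2)$ for which $\Phi_s'$ and $\chi_s/\chi$ are bounded below by a positive constant. It satisfies $\lambda\le\Phi'_s\le\Lambda$. One has $\Phi_1\ne\Phi$ unless $\theta=0$ or $\Phi$ is linear, and $\Phi_1(z)\to z\,\Phi(1)$ as $\theta\to\infty$.
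\end{proposition}

\begin{theorem}\label{t3}
Suppose that $d=2$ and $a_n\log n/n^2\to\theta\in[0,\infty)$.

{\rm(a)} The process $\pi^n$ converges in probability in $D([0,T],\mc U)$ to the unique bounded weak solution $\rho$ of
\begin{equation}\label{hyd}
\partial_t\rho=\Delta\Phi_1(\rho)\;,\qquad\rho(0,\cdot)=\rho_0\;.
\end{equation}

{\rm(b)} Let $(t,x)$ be uniform on $[0,T]\times\bb T^2_n$ and independent of the process. Put $U^n=(t,x/n)$, and let $\eta^{(s)}$ be the density of $\eta^n(t)$ in a square of side $\lfloor n^s\rfloor$ based at $x$. Then $(U^n,(\eta^{(s)})_{0<s<1})$ converges in finite-dimensional distributions to $(U,(Z_s)_{0<s<1})$. Here $U$ is uniform and, given $U$, the process $s\mapsto Z_{1-s}$ is the diffusion with generator $\mc A_{1-s}$ starting from $\rho(U)$.

{\rm(c)} For every cylinder function $f$ and continuous function $F$,
\begin{equation*}
E[F(U^n)f(\tau_x\eta^n(t))]\to E[F(U)\tilde f(Z_0)]\;.
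\end{equation*}
\end{theorem}

\begin{remark}
If $\Phi(z)=z$, then $\chi_s=\chi/(1+2\vartheta s)$ and $Z$ is a time-changed Wright--Fisher diffusion, as in \cite{CG}. For non-linear $\Phi$ and $\theta>0$, the voter dynamics changes the hydrodynamic equation, although its own drift and noise both vanish on the macroscopic scale.
\end{remark}

\begin{remark}
We do not treat the Gaussian fluctuations around \eqref{hyd}. The gradient condition is used throughout.
\end{remark}

The proofs are sketched in Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{t1} and does not involve the particle system. In Section \ref{s5} we prove the replacement lemmas and Theorem \ref{t2}. Theorem \ref{t3} is proved in Section \ref{s6}, and Proposition \ref{p1} in Section \ref{s7}.

\section{Sketch of the proofs}\label{s3}

Between two lengths $r<R$, measured in lattice units, the voter noise creates density fluctuations with a variance of order $(a_n/n^2)\int_{r^2}^{R^2}t^{-d/2}dt$. In dimension one the integral is carried by the largest scale. The usual replacement lemma therefore holds, and Theorem \ref{t2} reduces to Theorem \ref{t1}.

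To prove Theorem \ref{t1}, we compare an arbitrary solution with a diffusion on $N$ sites. The semigroup of this diffusion preserves $L^1$-Lipschitz functions for all times. Its second derivatives obey a maximum principle with a source on the diagonal. As $\Phi$ is not linear, the source contains the Laplacian of the first derivative. We control this Laplacian only up to a factor $\log N$, and only while the density stays near its initial profile. Both defects are harmless on time intervals of length $N^{-\beta}$. We mollify the test function on each such interval, and add the errors by means of the Lipschitz bound.

In dimension two all dyadic scales contribute equally. The space-time averages $Z_s,Y_s,X_s$ of $\eta$, $h$, $g/8$ on the scale $n^s$ become martingales as $s$ decreases. An energy identity gives the covariation of $Y$ and $Z$ in terms of $X$, and an $L^p$ estimate with $p>2$ controls the jumps. These two facts force $Y_s=\Phi_s(Z_s)$ and $X_s=\chi_s(Z_s)$.

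\section{Proof of Theorem \ref{t1}}\label{s4}

In this section $\Phi$ and $\mf a$ are as in Theorem \ref{t1}, and $\lambda\le\Phi'\le\Lambda$.

\subsection{Regularity}

\begin{proposition}\label{reg}
There exists $\alpha\in(0,1/15]$ such that, for every solution and all $0<t_0<t_1$, the $\alpha$-H\"older seminorm of $u$ on $[t_0,t_1]\times\bb T$ has finite moments of all orders. Moreover, $t^{-1}\int_0^tE\|u_s-u_0\|_{L^1}\,ds\to0$ as $t\to0$.
\end{proposition}

\begin{proof}
The martingales $M_t(F)$ extend to an orthogonal martingale measure with bounded intensity $\mf a(u)\,dx\,dt$. Let $z$ be its convolution with the heat kernel. By \cite{Wa}, $\mf z=1+\|z\|_{C^{1/5}([0,t_1]\times\bb T)}$ has all moments. The function $y=u-z$ is bounded, weakly continuous in time, and solves $\partial_ty=\partial_x^2[\Phi(u)-z]$.

For small $r>0$ put $\delta_rf=f(\cdot+r)-f$ and $w(t,x)=\int_x^{x+r}y(t,x')\,dx'$. Write $\delta_r\Phi(u)=A\,\delta_ru$ with $\lambda\le A\le\Lambda$. Then $\partial_xw=\delta_ry$ is bounded, and
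\begin{equation*}
\partial_tw=\partial_x(A\,\partial_xw)+\partial_xb\;,\qquad b=(A-1)\,\delta_rz\;.
\end{equation*}
The De Giorgi--Nash theorem \cite[Chapter III, \S10]{LSU} provides $\gamma=\gamma(\lambda,\Lambda)\in(0,1)$ such that
\begin{equation*}
|\delta_rw(t,x)|\le C(r/R)^\gamma\,\{\sup|w|+R\sup|b|\}\qquad\text{if } 2r\le R<\sqrt t\;.
\end{equation*}
Here $|w|\le r\mf z$ and $|b|\le Cr^{1/5}\mf z$. Take $R=r^{4/5}$. For $t\ge t_0$, the averages of $y_t$ over two adjacent intervals of length $r$ then differ by at most $C\mf z\,r^{\gamma/5}$. Summing over dyadic scales shows that $y_t$ is $\gamma/5$-H\"older. Mollifying the equation on the scale $\epsilon$ gives $|y_t-y_s|\le C\mf z(\epsilon^{\gamma/5}+|t-s|\epsilon^{-2})$. The choice $\epsilon=|t-s|^{1/3}$ proves the first claim, with $\alpha=\gamma/15$.

Let $Y_t$ be the mean-zero primitive of $y_t-u_0$, so that $\partial_tY=\partial_x[\Phi(u)-z]$. The energy identity reads
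\begin{equation*}
\tfrac12\|Y_t\|_{L^2}^2=-\int_0^t\<\Phi(u_s)-z_s,\,u_s-u_0-z_s\>\,ds\;.
\end{equation*}
Therefore
\begin{equation*}
\lambda\int_0^t\|u_s-u_0\|^2_{L^2}\,ds\le\int_0^t\big\{|\<\Phi(u_0),u_s-u_0\>|+C\mf z\|z_s\|_\infty\big\}\,ds\;.
\end{equation*}
The right-hand side is almost surely $o(t)$, by weak continuity. The second claim follows by bounded convergence.
\end{proof}

\subsection{Lattice diffusions}

Fix a large integer $N$. Constants below do not depend on $N$. For $j,k\in\bb T_N$, let $d(j,k)$ be the distance between $j/N$ and $k/N$ in $\bb T$. Let $(\Delta_Nv)_j=N^2(v_{j+1}+v_{j-1}-2v_j)$, let $q_t$ be the kernel of $e^{t\Delta_N}$, and put $|v|_1=N^{-1}\sum_j|v_j|$.

Let $\Phi^N$ and $\mf a^N-\chi/N$ be the Bernstein polynomials of degree $N$ of $\Phi$ and $\mf a$. Then $\Phi^N,\mf a^N$ are bounded in $C^2$, lie within $C/N$ of $\Phi,\mf a$, and agree with them at $0$ and $1$. Moreover, $\lambda\le(\Phi^N)'\le\Lambda$, and $\mf a^N/\chi$ is a polynomial which is positive on $[0,1]$. Consider on $[0,1]^{\bb T_N}$ the diffusion
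\begin{equation}\label{sde}
dv_j=(\Delta_N\Phi^N(v))_j\,dt+\sqrt{N\mf a^N(v_j)}\,dB_j\;.
\end{equation}

Its generator belongs to the following class. Let $Q=\prod_jI_j$ be a product of compact intervals. Let $\Phi_j$ be smooth maps of $I_j$ onto $[\Phi(0),\Phi(1)]$ with $\Phi_j'>0$. Let $\mf a_j$ be smooth, positive inside $I_j$, with simple zeros at both ends. Set
\begin{equation*}
\mc L=\sum_j\big(\Delta_N\Phi_\cdot(v_\cdot)\big)_j\,\partial_j+\frac N2\sum_j\mf a_j(v_j)\,\partial_j^2\;.
\end{equation*}
The drift points weakly inward on $\partial Q$, so $\mc L$ is a generalized Kimura operator. By the regularity theorem of Epstein and Mazzeo for these operators \cite[Section 1.4 and Chapter 10]{EM}, the equation $\partial_tf=\mc Lf$ with initial datum in $C^\infty(Q)$ has a solution in $C^\infty(\bb R_+\times Q)$. We use only this qualitative statement. It shows in particular that \eqref{sde} is well posed in law. Denote its semigroup by $\mc P^N_t$.

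Write $f_j=N\partial_jf$ and $f_{jk}=N^2\partial_j\partial_kf$. Differentiating the equation gives
\begin{align}
\partial_tf_j&=\mc Lf_j+\Phi_j'\,(\Delta_Nf_\cdot)_j+\tfrac N2\,\mf a_j'\,\partial_jf_j\;,\label{d1}\\
\partial_tf_{jk}&=\mc Gf_{jk}+N\mb 1_{j=k}\big\{\Phi_j''\,(\Delta_Nf_\cdot)_j+\tfrac12\mf a_j''f_{jj}\big\}\;,\label{d2}
\end{align}
where
\begin{equation*}
\mc G=\mc L+\Phi_j'\,\Delta_N^{(j)}+\Phi_k'\,\Delta_N^{(k)}+\tfrac N2(\mf a_j'\partial_j+\mf a_k'\partial_k)
\end{equation*}
and $\Delta_N^{(j)}$ acts on the index $j$.

The vector field $\mf a_j'\partial_j$ also points inward, and $\mf a_j$ vanishes at the ends of $I_j$. Hence $\mc L$, $\mc G$ and the operator in \eqref{d1} are non-positive at a maximum taken over $Q$ and the indices. They therefore satisfy the comparison principle. In particular, $\max_j\|f_j\|_\infty$ does not increase in time. By approximation,
\begin{equation}\label{lip}
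\mc P^N_t\ \text{preserves the class of $1$-Lipschitz functions for }|\cdot|_1\;.
\end{equation}

\subsection{Short-time estimates}

Set $\beta=\alpha^2/8$, $\delta=\alpha\beta/9$, and
\begin{equation*}
\tau=N^{-\beta},\quad R=N^{-\beta/3},\quad H=N^\delta,\quad\kappa=N^{-\delta},\quad m=\lceil N^{\alpha/4}\rceil\;.
\end{equation*}
Thus $HR^\alpha=\kappa^2$ and $Hm^{-\alpha}\le N^{\delta-2\beta}$. Let $\osc(v)=\max\{|v_j-v_k|:d(j,k)\le2/m\}$.

Fix $\bar v\in[0,1]^{\bb T_N}$ such that
\begin{equation}\label{adm}
|\bar v_j-\bar v_k|\le H\,d(j,k)^\alpha\;,
\end{equation}
and let $J=\{v\in[0,1]^{\bb T_N}:\|v-\bar v\|_\infty\le\kappa\}$. For a site $o$, put $A^o=(\Phi^N)'(\bar v_o)$, $q^o_t=q_{A^ot}$ and $\omega^o_j=\kappa+\mb 1\{d(j,o)>R\}$.

Recall the standard bound $\sum_j|\Delta_Nq_t(j)|\le C\min(N^2,1/t)$. By Bernstein's inequality, for $t\le\tau$ the mass of $q^o_t$ at distance more than $R/2$ from the origin is at most $C\exp(-cN^{\beta/3})$. Hence
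\begin{equation}\label{ker}
\begin{gathered}
\int_0^\tau\sum_j|\Delta_Nq_t^o(j)|\,dt\le C\log N\;,\\
\int_0^\tau\sum_j|\Delta_Nq^o_t(o-j)|\,\omega^o_j\,dt\le C\kappa\log N\to0\;.
\end{gathered}
\end{equation}

We modify the coefficients outside $J$. Extend $\Phi^N$ smoothly to $\bb R$, keeping its derivative in $[\lambda/2,2\Lambda]$ and its second derivative bounded. Let $\psi:\bb R\to[-2,2]$ be smooth, $1$-Lipschitz, and equal to the identity on $[-1,1]$. Define $\Phi_j$ by
\begin{equation*}
\Phi_j(\bar v_j)=\Phi^N(\bar v_j)\;,\qquad\Phi_j'(z)=(\Phi^N)'\big(\bar v_j+\kappa\psi((z-\bar v_j)/\kappa)\big)\;.
\end{equation*}
Let $I_j=\Phi_j^{-1}([\Phi(0),\Phi(1)])$ and $\mf a_j=\mf a^N\circ(\Phi^N)^{-1}\circ\Phi_j$. From now on, $\mc L$ denotes the corresponding operator. It agrees on $J$ with the generator of \eqref{sde}. The functions $\Phi_j,\mf a_j$ are bounded in $C^2(I_j)$, and $|\Phi_j'-A^o|\le C\omega^o_j$ on the whole of $I_j$.

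\begin{lemma}\label{back}
Let $G$ be $1$-Lipschitz for $|\cdot|_1$ on $[0,1]^{\bb T_N}$, with $|G|\le1$. There exists a smooth function $\hat G$ on $\bb R^{\bb T_N}$ such that $|\hat G|\le1$ and $|\hat G-G|\le C/m+\osc$ on $[0,1]^{\bb T_N}$, and such that the solution of $\partial_tf=\mc Lf$, $f(0)=\hat G$, satisfies on $[0,\tau]\times Q$
\begin{equation*}
|f|\le1\;,\qquad|f_j|\le C\;,\qquad|f_{jk}|+|(\Delta_Nf_\cdot)_j|\le Cm^2\log N\;.
\end{equation*}
\end{lemma}

\begin{proof}
Extend $G$ to $\bb R^{\bb T_N}$ by truncating each coordinate. For $0\le i<m$, let $B_i=\{j:i/m\le j/N<(i+1)/m\}$. Choose $\varphi_i\ge0$, supported on the sites $j$ with $j/N$ within $1/m$ of $i/m$, such that $|\varphi_i|_1=1$, $\varphi_i\le Cm$ and $|\Delta_N\varphi_i|\le Cm^3$. With independent standard Gaussian variables $\xi_i$, put
\begin{equation*}
\Gamma(y)=E\,G\Big(\sum_i(y_i+\xi_i/m)\mb 1_{B_i}\Big)\;,\qquad\hat G(v)=\Gamma\Big(\Big(N^{-1}\sum_j\varphi_i(j)v_j\Big)_i\Big)\;.
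\end{equation*}
The bound on $\hat G-G$ is immediate. We have $|\partial_i\Gamma|\le2/m$ and, by Gaussian integration by parts, $|\partial_i\partial_l\Gamma|\le2$. The supports of the $\varphi_i$ have bounded overlap. Hence, at time $0$, $|f_j|\le C$ and $|f_{jk}|+|\Delta_Nf_\cdot|\le Cm^2$. The bounds on $f$ and $f_j$ propagate by comparison.

Let $\mf X$ and $\mf Y$ be the suprema of $|(\Delta_Nf_\cdot)_j|$ and $|f_{jk}|$ over $[0,\tau]\times Q$ and the indices. They are finite because $f$ is smooth.

The function $\mf b(j)=\sqrt\tau\,(1-d(j,0)/\sqrt\tau)_+^2$ satisfies $\Delta_N\mf b\le-4N\mb 1_{j=0}+2/\sqrt\tau$. Therefore $\mc G[\mf b(j-k)]\le-cN\mb 1_{j=k}+C/\sqrt\tau$. By \eqref{d2}, for suitable constants $C_1,C_2$, the function
\begin{equation*}
Cm^2+C_1(\mf X+\mf Y)\{\mf b(j-k)+C_2t/\sqrt\tau\}
\end{equation*}
dominates $\pm f_{jk}$. Thus
\begin{equation}\label{b1}
\mf Y\le Cm^2+C\sqrt\tau\,(\mf X+\mf Y)\;.
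\end{equation}

Fix $o$ and $t\le\tau$, and let $w(s,v)=\sum_j\Delta_Nq^o_{t-s}(o-j)f_j(s,v)$, so that $w(t)=(\Delta_Nf_\cdot)_o(t)$. By \eqref{d1},
\begin{equation*}
(\partial_s-\mc L)w=\sum_j\Delta_Nq^o_{t-s}(o-j)\big\{(\Phi_j'-A^o)(\Delta_Nf_\cdot)_j+\tfrac12\mf a_j'f_{jj}\big\}\;.
\end{equation*}
The comparison principle for $\mc L$ and \eqref{ker} give $\mf X\le Cm^2+\mf X/2+C\,\mf Y\log N$. Since $\sqrt\tau\log N\to0$, this inequality and \eqref{b1} yield $\mf Y\le Cm^2$ and $\mf X\le Cm^2\log N$.
\end{proof}

We shall use twice the following remark. Consider at most $N^3$ continuous processes $\zeta$ on $[0,\tau]$ and a number $\mf s\ge1/N$. Suppose that, for all $p$,
\begin{equation}\label{sup}
\|\zeta_t\|_{L^p}\le C_p\,\mf s\;,\qquad\|\zeta_t-\zeta_s\|_{L^p}\le C_pN^3|t-s|^{1/2}\;.
\end{equation}
Then, with probability at least $1-C/N$, they are all bounded by $H\mf s$ on $[0,\tau]$. To see this, use Markov's inequality on a grid of mesh $N^{-20}$ and Kolmogorov's criterion between grid points. For lattice stochastic convolutions, the second bound in \eqref{sup} follows directly from the linear equation they solve.

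\begin{lemma}\label{stay}
Let $v$ solve \eqref{sde} with $v(0)=\bar v$. With probability at least $1-C/N$, one has $v(t)\in J$ and $\osc(v(t))\le CHm^{-\alpha}$ for all $t\le\tau$.
\end{lemma}

\begin{proof}
Let $z^o$ be the convolution of $q^o$ with the martingale part of \eqref{sde}. We have
\begin{equation*}
N\int_0^\tau\|q^o_t\|_2^2\,dt\le C\sqrt\tau\;,\qquad N\int_0^\tau\|q^o_t(\cdot+r)-q^o_t\|_2^2\,dt\le C\,d(r,0)\;.
\end{equation*}
By Burkholder's inequality and \eqref{sup}, outside an event of probability $C/N$,
\begin{equation*}
|z^o_o|\le H\tau^{1/4}\le\kappa^2\;,\qquad\osc(z^o)\le Hm^{-1/2}
\end{equation*}
on $[0,\tau]$, for all $o$. We work on the complement of that event.

Let $\mf t$ be the minimum of $\tau$ and the first time at which $w=v-\bar v$ satisfies $\|w\|_\infty=\kappa$. Write $\Phi^N(v_j)-\Phi^N(\bar v_j)=A_jw_j$. Up to time $\mf t$ we have $|A_j-A^o|\le C\omega^o_j$. By Duhamel's formula,
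\begin{equation*}
w_o(t)=\int_0^t\big(\Delta_Nq^o_{t-s}*[(A-A^o)w](s)\big)_o\,ds+\frac{\big(q^o_t*\Phi^N(\bar v)-\Phi^N(\bar v)\big)_o}{A^o}+z_o^o(t)\;.
\end{equation*}
The middle term is $O(\kappa^2)$ by \eqref{adm}. By \eqref{ker}, $\sup|w|\le\frac12\sup|w|+C\kappa^2$ on $[0,\mf t]$. Hence $\mf t=\tau$.

Now let $w_j=v_{j+r}-v_j$, where $d(r,0)\le2/m$. The drift of $w$ is $\Delta_N(Aw)$, for a new difference quotient $A$ which obeys the same bound. Duhamel's formula gives $\sup|w|\le H(2/m)^\alpha+\frac12\sup|w|+Hm^{-1/2}$.
\end{proof}

\subsection{Comparison with an arbitrary solution}

Let $\phi_j(x)=(1-N|x-j/N|)_+$. For $u\in\mc U$, put $u^N_j=N\<u,\phi_j\>$. The map $u\mapsto u^N$ is a contraction from $L^1$ to $|\cdot|_1$.

\begin{proposition}\label{win}
Let $u$ be a solution which is continuous on $\bb R_+\times\bb T$, and let $t\le\tau$. Let $\mc E$ be the event that the $\alpha$-H\"older seminorm of $u$ on $[0,t]\times\bb T$ is at most $H$. For every $G$ which is $1$-Lipschitz for $|\cdot|_1$,
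\begin{equation*}
\big|E\,G(u_t^N)-\mc P^N_tG(u_0^N)\big|\le CN^{\delta-2\beta}+C\,P[\mc E^c]\;.
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that $|G|\le1$ and $P[\mc E]>0$. Then $\bar v=u_0^N$ satisfies \eqref{adm}. Let $f$ be given by Lemma \ref{back}. For the diffusion \eqref{sde}, $f(t-s,v(s))$ is a martingale until $v$ leaves $J$. By Lemma \ref{stay},
\begin{equation}\label{w1}
|\mc P^N_tG(\bar v)-f(t,\bar v)|\le CN^{\delta-2\beta}\;.
\end{equation}

As $u$ is continuous, we may test the equation with $\phi_j$. This gives
\begin{equation*}
du^N_j=\big(\Delta_N\Phi(u(\cdot/N))\big)_j\,ds+N\,dM(\phi_j)\;.
\end{equation*}
The noises at neighbouring sites are correlated, and we correct this first. Let $\mf c_j$ be the indicator of the interval of length $1/N$ centered at $j/N$. Define $\zeta$ by
\begin{equation*}
d\zeta_j=(\Delta_N\zeta)_j\,ds+N\,dM(\mf c_j-\phi_j)\;,\qquad\zeta(0)=0\;.
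\end{equation*}
For any coefficients $b_j$, the function $\sum_jb_j(\mf c_j-\phi_j)$ is bounded by $|b_{j+1}-b_j|$ on $[j/N,(j+1)/N]$. Moreover,
\begin{equation*}
N\int_0^\infty\sum_j[q_s(j+1)-q_s(j)]^2\,ds\le\frac1{2N}\;.
\end{equation*}
So \eqref{sup} holds with $\mf s=N^{-1/2}$. With probability at least $1-C/N$, $\|\zeta\|_\infty<\iota:=N^{-1/4}$ on $[0,\tau]$.

Put $V=\iota+(1-2\iota)(u^N+\zeta)$. Let $\mf t$ be the first time $s$ at which one of the following inequalities holds:
\begin{equation*}
\|\zeta(s)\|_\infty\ge\iota\;,\qquad\|u_s-u_0\|_\infty\ge\kappa/2\;,\qquad\max_{|x-y|\le1/N}|u_s(x)-u_s(y)|\ge2HN^{-\alpha}\;.
\end{equation*}
Since $H\tau^\alpha=\kappa^8$, we have $P[\mf t\le t]\le P[\mc E^c]+C/N$. Up to time $\mf t$, $V$ belongs to $J$, and $|V_j-u(x)|\le CHN^{-\alpha}$ for $|x-j/N|\le1/N$. Furthermore,
\begin{equation*}
dV_j=(1-2\iota)\big\{\big(\Delta_N[\Phi(u(\cdot/N))+\zeta]\big)_j\,ds+N\,dM(\mf c_j)\big\}\;,
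\end{equation*}
and the martingales $M(\mf c_j)$ are orthogonal. By It\^o's formula and a summation by parts, the drift of $f(t-s,V(s))$ equals
\begin{equation*}
\frac1N\sum_j\big\{\epsilon_j\,(\Delta_Nf_\cdot)_j+\tfrac12\epsilon'_jf_{jj}\big\}\;,
\end{equation*}
where
\begin{gather*}
\epsilon_j=(1-2\iota)[\Phi(u(j/N))+\zeta_j]-\Phi^N(V_j)\;,\\
\epsilon_j'=(1-2\iota)^2N\<\mf a(u),\mf c_j\>-\mf a^N(V_j)\;.
\end{gather*}
Both errors are $O(HN^{-\alpha})$. By Lemma \ref{back}, the drift is $O(HN^{-\alpha}m^2\log N)$, which is $O(N^{\delta-2\beta})$.

Finally, $|f(t,V(0))-f(t,\bar v)|\le C\iota$. On $\mc E\cap\{\mf t>t\}$, we have $|\hat G(V(t))-G(u_t^N)|\le CN^{\delta-2\beta}$. Optional stopping and \eqref{w1} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Continuity was proved in Proposition \ref{reg}. Fix $\Psi$, and let $G(v)$ be the value of $\Psi$ at the step function associated to $v$. Fix $0<s<t$, and divide $[s,t]$ by points $t_k$ into at most $1+tN^\beta$ intervals of length at most $\tau$.

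Given the past up to $t_k$, the shifted process is a continuous solution. By \eqref{lip}, Proposition \ref{win} applies to it with the test function $\mc P^N_{t-t_{k+1}}G$. Sum over $k$ and use Proposition \ref{reg} to obtain
\begin{equation*}
\big|E\,G(u^N_t)-E\,\mc P^N_{t-s}G(u^N_s)\big|\le C(1+tN^\beta)\big(N^{\delta-2\beta}+C_{s,t}N^{-1}\big)\to0\;.
\end{equation*}
The same holds for $u'$. Since $G(u_t^N)\to\Psi(u_t)$, another use of \eqref{lip} gives
\begin{equation*}
|E\Psi(u_t)-E\Psi(u_t')|\le E\|u_s-u_0\|_{L^1}+\|u_0-u_0'\|_{L^1}+E\|u_s'-u'_0\|_{L^1}\;.
\end{equation*}
Average over $s\in(0,\epsilon)$ and let $\epsilon\to0$ to get \eqref{contr}. In particular, the initial condition determines the one-dimensional distributions. This implies uniqueness for the martingale problem \cite[Theorem 4.4.2]{EK}.
\end{proof}

\section{The replacement lemmas}\label{s5}

In this section and the next, time is measured in microscopic units, and $\varepsilon=a_n/n^2\to0$. A cylinder function $f$ is identified with the field $f(t,x)=f(\tau_x\eta^n(t/n^2))$, $0\le t\le Tn^2$, extended by zero to other times. The field associated to $\eta_0$ is denoted by $\eta$. We write $\mb E$ for the expectation over the process and over an independent uniform point $(t,x)\in[0,Tn^2]\times\bb T^d_n$. The corresponding norms are $\|\cdot\|_p$.

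Let $\nabla_jF(x)=F(x+e_j)-F(x)$ and $\Delta_{jk}F(x)=\nabla_jF(x)-\nabla_jF(x-e_k)$. Put $\Delta=\sum_j\Delta_{jj}$ and $P_\sigma=e^{\sigma\Delta}$, and denote the kernel of $P_\sigma$ by the same letter. In Fourier variables, $\Delta_{jk}\Delta^{-1}$ is a contraction on mean-zero functions in $\ell^2$. By \eqref{grad},
\begin{equation}\label{eq}
d\eta=\Big\{\Delta h+\sum_{j,k}\Delta_{jk}^*\varrho_{jk}\Big\}\,dt+dM\;,\qquad\varrho_{jk}=h_{jk}-\delta_{jk}h+\varepsilon\,\delta_{jk}\,\eta\;,
\end{equation}
where the martingales $M_x$ satisfy
\begin{equation}\label{qv}
\frac d{dt}\Big\<\sum_xF_xM_x\Big\>=\varepsilon\sum_xF_x^2\,g(t,x)+O\Big(\sum_x|\nabla F(x)|^2\Big)\;.
\end{equation}

\begin{lemma}\label{one}
There exists $\ell=\ell_n\to\infty$, $\ell\le\log n$, such that $\|P_{\ell^2}f-\tilde f(P_{\ell^2}\eta)\|_2\to0$ for every cylinder function $f$. In particular, $\|P_{r^2}\varrho_{jk}\|_2\to0$ for $r\ge\ell$.
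\end{lemma}

\begin{proof}
The entropy with respect to the uniform measure on $\Omega_n$ is at most $n^d\log2$. In macroscopic time, the voter dynamics produces entropy at rate at most $Ca_nn^d$ \cite[Section 4]{JL}. The exclusion Dirichlet form per site, averaged in time, is therefore at most $C(1+a_n)/n^2$, which vanishes. As in \cite[Section 5.4]{KL}, every limit point of the averaged law of $\tau_x\eta$ is exchangeable, and is thus a mixture of Bernoulli measures. The law of large numbers gives the claim when $n\to\infty$ and then $\ell\to\infty$. A diagonal argument produces $\ell_n$.
\end{proof}

\begin{lemma}\label{en}
Let $\ell\le r\le R\le2n$ and $R\le K\le\infty$. Let $W$ be an adapted field such that $|W|\le1$, $|\partial_tW|\le K^{-2}$ and $|W(t,x)-W(t,y)|\le|x-y|/K$. Put $\mf g=\varepsilon\int_{r^2}^{R^2}P_{2\sigma}(0)\,d\sigma$. Then
\begin{equation*}
\mb E\big[W\,h\,(P_{2r^2}-P_{2R^2})\eta\big]=\mf g\,\mb E[Wg]+O\Big((1+\mf g)\frac RK+\frac{R^2}{n^2}\Big)+o(1)\;.
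\end{equation*}
\end{lemma}

\begin{proof}
Apply Dynkin's formula to $W(P_\sigma\eta)^2$. By \eqref{eq}, \eqref{qv} and the bound $\sum_x|\nabla P_\sigma(x)|^2\le C\sigma^{-1-d/2}$,
\begin{equation*}
2\,\mb E\Big[W\,(P_\sigma\eta)\,P_\sigma\Big(\Delta h+\sum_{j,k}\Delta_{jk}^*\varrho_{jk}\Big)\Big]+\varepsilon\,\mb E\Big[W\sum_yP_\sigma(y)^2g(t,x+y)\Big]
\end{equation*}
is $O(n^{-2}+K^{-2}+\sigma^{-1-d/2})$. We sum by parts and move $W$ across the kernels. The errors are controlled by the standard estimates
\begin{equation*}
\sum_y|y|\,|\Delta_{jk}P_\sigma(y)|\le C\sigma^{-1/2}\;,\qquad\sum_y|y|\,P_\sigma(y)^2\le C\sigma^{1/2}P_{2\sigma}(0)\;.
\end{equation*}
Up to $O(K^{-1}\sigma^{-1/2}+\varepsilon P_{2\sigma}(0)R/K)$, the expression becomes
\begin{equation*}
2\,\mb E[Wh\,\Delta P_{2\sigma}\eta]+2\sum_{j,k}\mb E[W\varrho_{jk}\,\Delta_{jk}P_{2\sigma}\eta]+\varepsilon P_{2\sigma}(0)\,\mb E[Wg]\;.
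\end{equation*}
Integrate over $\sigma\in[r^2,R^2]$, using $2\Delta P_{2\sigma}=\partial_\sigma P_{2\sigma}$. The middle terms give
\begin{equation*}
\mb E\big[W\varrho_{jk}\,\Delta_{jk}\Delta^{-1}(P_{2R^2}-P_{2r^2})\eta\big]\;.
\end{equation*}
This is bounded by $\|P_{r^2}(W\varrho_{jk})\|_2\le Cr/K+o(1)$, by Lemma \ref{one}.
\end{proof}

\begin{lemma}\label{two}
Let $\ell\le r$ and $R\le n$, with $r/R\to0$, and put $u=P_{r^2}\eta$. Suppose that $\mb E[(P_{r^2}h-\Psi(u))\,(1-P_{2R^2})u]\to0$ for some function $\Psi$ with $\Psi'\ge\lambda$. Then
\begin{equation*}
\|u-P_{R^2}\eta\|_2^2\le C\varepsilon\int_{r^2}^{2R^2}\sigma^{-d/2}\,d\sigma+C\frac{R^2}{n^2}+o(1)\;.
\end{equation*}
The hypothesis holds for $r=\ell$ and $\Psi=\Phi$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{en} with $W=1$, and with $R^2$ replaced by $R^2+r^2$. It shows that $\mb E[\Psi(u)(1-P_{2R^2})u]$ is bounded by the right-hand side. On the other hand, this expectation equals
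\begin{equation*}
\tfrac12\sum_yP_{2R^2}(y)\,\mb E\big[(\Psi(u(\cdot+y))-\Psi(u))\,(u(\cdot+y)-u)\big]\;,
\end{equation*}
which is at least $\lambda\,\mb E[u(1-P_{2R^2})u]\ge\lambda\|u-P_{R^2}u\|_2^2$. Finally, $P_{R^2}u-P_{R^2}\eta=O(r^2/R^2)$. The last claim is Lemma \ref{one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $F\in C^\infty(\bb T)$ and return to macroscopic time. By \eqref{eq} and \eqref{qv}, the process $n^{-1}\sum_xF(x/n)\eta^n_x(t)$ has jumps of size $O(1/n)$. Up to $o(1)$, its drift and the derivative of its bracket are
\begin{equation*}
\frac1n\sum_xF''(x/n)\,h(\tau_x\eta)\qquad\text{and}\qquad\frac\theta n\sum_xF(x/n)^2g(\tau_x\eta)\;.
\end{equation*}
Both are bounded. Hence $\pi^n$ is tight, and its limit points have continuous paths.

Take $r=\ell$ and $R=\epsilon n$ in Lemma \ref{two} to get $\|P_{\ell^2}\eta-P_{\epsilon^2n^2}\eta\|_2^2\le C\epsilon+o(1)$. Together with Lemma \ref{one}, this allows us to replace $h$ and $g$ in the time integrals by $\Phi(P_{\epsilon^2n^2}\eta)$ and $4\chi(P_{\epsilon^2n^2}\eta)$. The error in $L^1$ is at most $C\sqrt\epsilon+o(1)$.

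By the local limit theorem, $P_{\epsilon^2n^2}\eta$ is uniformly close to the convolution of $\pi^n$ with the heat kernel of $\bb T$ at time $\epsilon^2$. This convolution is a continuous map from $\mc U$ to $C(\bb T)$. The martingales are uniformly bounded on $[0,T]$, so we may let $n\to\infty$ and then $\epsilon\to0$. Since $T$ is arbitrary, every limit point solves \eqref{spde} with $\mf a=4\theta\chi$. Theorem \ref{t1} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s6}

Here $d=2$ and $\varepsilon\log n\to\theta$. It is enough to show that every subsequence has a further subsequence along which the conclusions hold. We extract subsequences without changing the notation.

\subsection{The limit martingales}

Define the space-time average
\begin{equation*}
S_rf(t,\cdot)=r^{-2}\int_{t-r^2}^tP_{r^2}f(t',\cdot)\,dt'\;,
\end{equation*}
and put $\mb Z^n_s=(Z^n_s,Y^n_s,X^n_s)=S_{n^s}(\eta,h,g/8)$ for $0<s<1$. These fields are bounded and adapted. Their Lipschitz constants are $O(n^{-s})$ in space and $O(n^{-2s})$ in time.

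Take Fourier transforms on $\bb R\times\bb T^2_n$. Let $\omega$ be the time frequency and $\mu$ the eigenvalue of $-\Delta$. Define $s_1,s_2$ by $\mu=n^{-2s_1}$ and $|\omega|=n^{-2s_2}$, and truncate them to $[0,1]$. For $f=\eta,h,g$, let $\mf m_n^f$ be the image on $[0,1]^2$ of the expected spectral measure of $f$, normalized to have mass $\|f\|_2^2$. We may assume that $\mf m^f_n\to\mf m^f$.

Fix a countable dense set $\mc S\subset(0,1)$ which contains no atom of the marginals of these three limits. Let $\Pi_s$ be the spectral projection on $\{s_1>s,\,s_2>s\}$. In the next assertion, time may be integrated over all of $\bb R$ in the norms.

\begin{asser}\label{as}
Let $s\in\mc S$ and $f=\eta$, $h$ or $g$. Then $\|S_{n^s}f-\Pi_sf\|_2\to0$, and
\begin{equation}\label{cont}
\lim_{s'\to s}\limsup_n\|S_{n^{s'}}f-S_{n^s}f\|_2=0\;.
\end{equation}
Moreover, $\mf m^\eta\{s_2<s_1\}=0$. Consequently, $P_{cn^{2s}}\eta-Z^n_s\to0$ for every $c>0$, and $\eta^{(s)}-Z^n_s\to0$, both in $L^2$.
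\end{asser}

\begin{proof}
The multiplier of $S_{n^s}$ is bounded. It converges to the indicator of $\{s_1>s,s_2>s\}$, uniformly away from the lines $s_1=s$ and $s_2=s$. These lines are $\mf m^f$-null, which proves the first two claims.

Let $s'<s''$. By \eqref{eq} and \eqref{qv}, the increments of $P_{n^{2s''}}\eta$ over times at most $n^{2s'}$ vanish in $L^2$. Thus $\mf m^\eta\{s_2<s',\,s_1>s''\}=0$, and the third claim follows. The multipliers of the two spatial averages converge to the indicator of $\{s_1>s\}$ away from the line $s_1=s$. This indicator agrees $\mf m^\eta$-almost everywhere with that of $\{s_1>s,s_2>s\}$.
\end{proof}

Regard $U^n=(t/n^2,x/n)$ and $\mb Z^n_s$ as random variables under $\mb E$. We may assume that $(U^n,(\mb Z^n_s)_{s\in\mc S})$ converges in law to some $(U,(\mb Z_s)_{s\in\mc S})$, where $\mb Z_s=(Z_s,Y_s,X_s)$. Let $\mc F_s$ be generated by $U$ and by $\mb Z_{s'}$, $s'\ge s$.

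\begin{proposition}\label{lim}
There exist $p\in(2,3)$ and $\gamma\ge1$, with $\gamma(1-\lambda/\Lambda)<1$, such that for all $s<s'$ in $\mc S$,
\begin{gather}
E[\mb Z_s\,|\,\mc F_{s'}]=\mb Z_{s'}\;,\label{m1}\\
E[(Y_s-Y_{s'})(Z_s-Z_{s'})\,|\,\mc F_{s'}]=2\vartheta\,(s'-s)\,X_{s'}\;,\label{m2}\\
\|Z_s-Z_{s'}\|_p\le\gamma\,\big\|\Lambda^{-1}(Y_s-Y_{s'})-(Z_s-Z_{s'})\big\|_p+C\sqrt{s'-s}\;,\label{m3}\\
\|Y_s-\Phi(Z_s)\|_2+\|X_s-\chi(Z_s)\|_2\le C\sqrt s\;.\label{m4}
\end{gather}
\end{proposition}

\begin{proof}
Put $r=n^s$ and $R=n^{s'}$. Let $W$ be a smooth bounded function of $U^n$ and of finitely many $\mb Z^n_{s''}$ with $s''>s'$. By \eqref{cont}, it is enough to test \eqref{m1} and \eqref{m2} against such functions. The field $W$ is adapted and varies on a scale $K\gg R$. Hence, for every bounded field $f$, both $\mb E[WS_rf]$ and $\mb E[WS_Rf]$ equal $\mb E[Wf]+o(1)$. This proves \eqref{m1}.

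Apply Lemma \ref{en} to $W$. Since $P_{2\sigma}(0)\sim1/(8\pi\sigma)$ for $1\ll\sigma\ll n^2$, we have $\mf g\to\vartheta(s'-s)/4$. Also $\mb E[Wg]=8\,\mb E[WX^n_{s'}]+o(1)$. By Assertion \ref{as}, it follows that
\begin{equation*}
\mb E[W\,h\,(Z^n_s-Z^n_{s'})]=2\vartheta(s'-s)\,\mb E[WX^n_{s'}]+o(1)\;.
\end{equation*}
The factor $W(Z^n_s-Z^n_{s'})$ varies on the scale $r$, so $h$ may be replaced by $Y^n_{s''}$ for any $s''<s$. Let $n\to\infty$ and then $s''\uparrow s$. In view of \eqref{cont} and \eqref{m1}, we obtain \eqref{m2}.

We turn to \eqref{m3}. Let $\mc Tf(t)=\int_0^t\Lambda\Delta P_{\Lambda(t-t')}f(t')\,dt'$. Its multiplier is $-\Lambda\mu/(i\omega+\Lambda\mu)$, so its norm on $L^2$ is at most $1$. Symmetric Markov semigroups have maximal $L^q$ regularity for $1<q<\infty$ \cite{Lam}. Applied to the disjoint union of the tori, with time rescaled to a fixed interval, this bounds the norm of $\mc T$ on $L^4$ uniformly in $n$. By the Riesz--Thorin theorem, we can fix $p$ close to $2$ and a bound $\gamma$ on the $L^p$ norm such that $\gamma(1-\lambda/\Lambda)<1$.

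Let $B=S_r-S_R$, and let $\mf k_t$ be the image under $B$ of the kernel $\mb 1_{t\ge0}P_{\Lambda t}$. Apply $B$ to Duhamel's formula for \eqref{eq}:
\begin{equation}\label{duh}
\begin{gathered}
B\eta=\mc TB\Big(\frac h\Lambda-\eta\Big)+\int_0^t\mf k_{t-t'}*dM_{t'}+\mf R\;,\\
\mf R=\mf k_t*\eta(0)+\frac1\Lambda\sum_{j,k}\Delta_{jk}^*\Delta^{-1}\mc TB\varrho_{jk}\;.
\end{gathered}
\end{equation}
For all $t$, $\|\mf k_t\|_\infty\le Cr^{-2}$ and $\|\nabla\mf k_t\|^2_{\ell^2}\le C(r^2+t)^{-2}$. For $t\le2R^2$, $\|\mf k_t\|_{\ell^2}^2\le C/(r^2+t)$. For $t\ge2R^2$, $\mf k_t$ is a difference of two averages of kernels $P_\sigma$ with $\sigma=\Lambda t+O(R^2)$ and $\sigma\ge\Lambda t/2$. Hence $\|\mf k_t\|^2_{\ell^2}\le CR^4t^{-3}$ and $\|\mf k_t\|_{\ell^1}\le CR^2/t$ in that range.

By \eqref{qv}, the stochastic integral in \eqref{duh} has a bracket bounded by $C\varepsilon\log(R/r)+o(1)$, and its jumps are $O(r^{-2})$. By Burkholder's inequality, its $L^4$ norm is at most $C\sqrt{s'-s}+o(1)$. The remainder $\mf R$ vanishes in $L^2$, by the $\ell^1$ bound and Lemma \ref{one}. It is bounded in $L^4$, because all other terms in \eqref{duh} are. So it vanishes in $L^p$. Taking $L^p$ norms in \eqref{duh} yields \eqref{m3}.

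Finally, Lemma \ref{two} with $r=\ell$ and $R=n^s$, together with Assertion \ref{as}, gives
\begin{equation}\label{bot}
\limsup_n\|P_{\ell^2}\eta-Z^n_s\|_2^2\le Cs\;,\qquad s\in\mc S\;.
\end{equation}
Let $s<s''<2s$, $s''\in\mc S$. By Lemma \ref{one} and \eqref{bot},
\begin{equation*}
Y^n_s=S_{n^s}\Phi(P_{\ell^2}\eta)+o(1)=S_{n^s}\Phi(Z^n_{s''})+O(\sqrt s)=\Phi(Z^n_{s''})+O(\sqrt s)
\end{equation*}
in $L^2$. The same holds for $X^n_s$ and $\chi$. Let $s''\downarrow s$ to obtain \eqref{m4}.
\end{proof}

\subsection{Identification of the martingales}

\begin{proposition}\label{id}
For all $s\in\mc S$, $Y_s=\Phi_s(Z_s)$ and $X_s=\chi_s(Z_s)$. The process $Z$ has a continuous extension to $[0,1]$, and $s\mapsto Z_{1-s}$ is a diffusion with generator $\mc A_{1-s}$ with respect to the filtration $(\mc F_{1-s})$.
\end{proposition}

\begin{proof}
Put $\mb e_s=(Y_s-\Phi_s(Z_s),\,X_s-\chi_s(Z_s))$. By martingale convergence, $\mb Z_0=\lim_{s\downarrow0}\mb Z_s$ exists, and \eqref{m1}--\eqref{m3} extend to $s=0$. By \eqref{m4}, $\mb e_0=0$.

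Fix $s<s'$ in $\mc S\cup\{0\}$, and write $E'$ for the conditional expectation given $\mc F_{s'}$. Set
\begin{equation*}
\delta=s'-s,\quad\zeta=Z_s-Z_{s'},\quad m_q=E'|\zeta|^q,\quad\bar{\mb e}=E'\mb e_s,\quad v^2=E'|\mb e_s-\bar{\mb e}|^2.
\end{equation*}
All these quantities are bounded, and all constants below are deterministic.

Since $E'\zeta=0$, \eqref{m2} gives
\begin{equation}\label{i0}
E'\big[(\Phi_s(Z_s)-\Phi_s(Z_{s'}))\,\zeta\big]=2\vartheta\delta X_{s'}+O(v\sqrt{m_2})\;.
\end{equation}
The left-hand side is at least $\lambda m_2$. Therefore
\begin{equation}\label{i1}
m_2\le C(\delta+v^2)\;.
\end{equation}

Next, $Y_s-Y_{s'}$ is the sum of $\Phi_s(Z_s)-\Phi_s(Z_{s'})$, of the first coordinate of $\mb e_s-\bar{\mb e}$, and of $\Phi_s(Z_{s'})-E'\Phi_s(Z_s)$. The last term is $O(m_2)$. Moreover,
\begin{equation*}
\big|\Lambda^{-1}(\Phi_s(Z_s)-\Phi_s(Z_{s'}))-\zeta\big|\le(1-\lambda/\Lambda)\,|\zeta|\;.
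\end{equation*}
Insert this decomposition in \eqref{m3}, and absorb the last contribution in the left-hand side. By \eqref{i1} and the boundedness of $\mb e$,
\begin{equation}\label{i2}
E\,m_p\le C(\delta^{p/2}+E\,v^2)\;.
\end{equation}

Put $\mc R=\delta|\mb e_{s'}|+\delta^2+m_p+v\sqrt\delta+v^2$. Since $m_3\le m_p$, a Taylor expansion in \eqref{i0} gives
\begin{equation*}
\Phi'_s(Z_{s'})\,m_2=2\vartheta\delta\,\chi_s(Z_{s'})+O(\mc R)\;.
\end{equation*}
Hence, for $F\in C^3([0,1])$,
\begin{equation}\label{i3}
E'F(Z_s)-F(Z_{s'})=\delta\,(\mc A_sF)(Z_{s'})+O(\|F\|_{C^3}\,\mc R)\;.
\end{equation}
By \eqref{m1},
\begin{equation}\label{i4}
\mb e_{s'}-\bar{\mb e}=E'(\Phi_s,\chi_s)(Z_s)-(\Phi_{s'},\chi_{s'})(Z_{s'})\;.
\end{equation}
By \eqref{i3} and \eqref{flow}, the right-hand side is $O(\mc R)$.

Suppose that $|\mb e_{s'}|\le\epsilon_0$ almost surely. Then
\begin{equation*}
|\mb e_{s'}|^2-|\bar{\mb e}|^2\le2\,|\mb e_{s'}|\,|\mb e_{s'}-\bar{\mb e}|\le C\delta|\mb e_{s'}|^2+\tfrac12v^2+C\epsilon_0(\delta^2+m_p+v^2)\;.
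\end{equation*}
Take expectations, and use \eqref{i2} and the identity $E|\bar{\mb e}|^2=E|\mb e_s|^2-Ev^2$. If $\epsilon_0$ is a sufficiently small constant, the total coefficient of $Ev^2$ is negative. Thus
\begin{equation}\label{i5}
E|\mb e_{s'}|^2\le E|\mb e_s|^2+C\delta\,E|\mb e_{s'}|^2+C\delta^{p/2}\;.
\end{equation}

Now assume that $\mb e_{s_0}=0$ for some $s_0\in\mc S\cup\{0\}$. Take $s=s_0$ in \eqref{i1} and \eqref{i4}, so that $v=0$. This gives $|\mb e_{s'}|\le C(s'-s_0)$ almost surely. Hence \eqref{i5} is valid on an interval $[s_0,s_0+\epsilon_1]$, where $\epsilon_1>0$ does not depend on $s_0$. Iterate \eqref{i5} along partitions of this interval by points of $\mc S$, with vanishing mesh. Since $p>2$, we get $\mb e=0$ on the interval. Starting from $s_0=0$, finitely many such steps show that $\mb e\equiv0$.

It follows that $v=0$ and $E|Z_s-Z_{s'}|^p\le C|s-s'|^{p/2}$. Kolmogorov's criterion gives the continuous extension. In \eqref{i3} we now have $E\mc R\le C\delta^{p/2}$. Summing over partitions shows that $Z_{1-s}$ solves the martingale problem for $\mc A_{1-s}$. This problem is well posed by the Yamada--Watanabe theorem, because $\chi_s/\Phi_s'$ is Lipschitz.
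\end{proof}

\subsection{The macroscopic scale}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $s\in\mc S$ and $0<\epsilon<1$. Put $r=n^s$, $R=\epsilon n$ and $u=P_{r^2}\eta$. We check the hypothesis of Lemma \ref{two} with $\Psi=\Phi_s$. By Assertion \ref{as}, the field $(1-P_{2R^2})u$ is asymptotically in the range of $\Pi_s$, and $\Pi_sP_{r^2}h-Y^n_s\to0$. In the pairing with this field, we may therefore replace $P_{r^2}h$ by $Y^n_s$. By Proposition \ref{id}, $\|Y^n_s-\Phi_s(u)\|_2\to0$. The lemma thus applies, and gives
\begin{equation}\label{top}
\limsup_n\|Z^n_s-P_{\epsilon^2n^2}\eta\|_2^2\le C(1-s)+C\epsilon^2\;.
\end{equation}
The same bound follows for $\|Y^n_s-\Phi_1(P_{\epsilon^2n^2}\eta)\|_2^2$.

As in the proof of Theorem \ref{t2}, $\pi^n$ is tight. Test \eqref{eq} with a smooth macroscopic function of space and time. The martingale has variance $O(\varepsilon+n^{-2})$, and the terms $\varrho_{jk}$ vanish by Lemma \ref{one}. Since the test function is smooth, $h$ may be replaced by $Y^n_s$, and then by $\Phi_1(P_{\epsilon^2n^2}\eta)$. Let $n\to\infty$, $s\uparrow1$ and $\epsilon\to0$. Every limit point is concentrated on bounded weak solutions of \eqref{hyd}. As $\Phi_1$ is increasing, the $H^{-1}$ distance between two such solutions does not increase, so there is only one. This proves (a).

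By (a) and \eqref{top}, $Z_1=\rho(U)$. Proposition \ref{id} and Assertion \ref{as} then give (b) for exponents in $\mc S$. For $s<s'$ in $\mc S$,
\begin{equation*}
\mf m^\eta\{s<s_1<s'\}=E|Z_s-Z_{s'}|^2\le C(s'-s)\;.
\end{equation*}
So the first marginal of $\mf m^\eta$ has no atom in $(0,1)$, and (b) extends to all exponents. Statement (c) follows from Lemma \ref{one} and \eqref{bot}, by letting $s\downarrow0$.
\end{proof}

\section{The renormalization flow}\label{s7}

\begin{proof}[Proof of Proposition \ref{p1}]
We may assume that $\vartheta>0$. Identify functions of $z\in[0,1]$ with zonal functions on the unit sphere $\bb S^2$, through $z=(1+x_3)/2$. The normalized area becomes $dz$, and $\operatorname{div}(A\nabla f)=(A\chi f')'$. The degeneracy at $z=0,1$ thereby disappears.

Let $\mc K$ be the set of continuous zonal functions $A(s,\cdot)$, $0\le s\le1$, with values in $[\Lambda^{-1}e^{-2\vartheta/\lambda},\lambda^{-1}]$. For $A\in\mc K$, let $\mf p$ and $\mf q$ be the weak solutions of
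\begin{equation}\label{sph}
\partial_sf=\vartheta\operatorname{div}(A\nabla f)
\end{equation}
starting from $\Phi'$ and $\chi'$, respectively. They are zonal, $\lambda\le\mf p\le\Lambda$, and $\int_0^1\mf q\,dz=0$. By the De Giorgi--Nash theorem, they are bounded in a H\"older space, uniformly in $A$. By the energy estimate, they depend continuously on $A$.

Put $\mf Q=\int_0^z\mf q$. For smooth $A$, it solves $\partial_s\mf Q=\vartheta A\chi\mf Q''$ and vanishes at $0$ and $1$. By comparison, $e^{-2\vartheta/\lambda}\chi\le\mf Q\le\chi$. These bounds extend to all $A\in\mc K$ by approximation.

Near the pole $z=0$, use coordinates $w\in\bb R^2$ with $|w|^2=z$. Then $\mf Q/z=\int_0^1\mf q(\sqrt t\,w)\,dt$, and a similar formula holds near the other pole. So $\mf Q/\chi$ is as regular as $\mf q$ in every parabolic H\"older space.

The map $A\mapsto\mf Q/(\chi\mf p)$ is therefore continuous and compact from $\mc K$ to itself. By Schauder's theorem it has a fixed point $A$, which is H\"older continuous. The Schauder estimates for \eqref{sph} \cite{LSU} make $\mf p$ and $\mf q$ one derivative smoother than $A$. By iteration, all three are smooth on $[0,1]\times\bb S^2$, and hence smooth in $(s,z)\in[0,1]^2$. The functions $\Phi_s=\int_0^z\mf p$ and $\chi_s=\mf Q$ solve \eqref{flow}.

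Given two solutions, Hardy's inequality bounds the difference of their coefficients $A$ in $L^2$ by the difference of the pairs $(\mf p,\mf q)$ in $L^2$. The energy estimate for \eqref{sph} and Gronwall's lemma then give uniqueness.

We have
\begin{equation*}
\frac d{ds}\int_0^1(\Phi_s')^2\,dz=-2\vartheta\int_0^1\frac{\chi_s}{\Phi_s'}\,(\Phi_s'')^2\,dz\;.
\end{equation*}
The right-hand side is non-positive, and it is negative at $s=0$ unless $\Phi$ is linear. Hence $\Phi_1\neq\Phi$ for non-linear $\Phi$.

Finally, $\Phi_s(z)-z\Phi(1)$ and $\chi_s$ solve the same linear equation and vanish at $0$ and $1$. Hence $|\Phi_s(z)-z\Phi(1)|\le C\chi_s(z)$, where $C$ depends only on $\Phi$. Let $b_s=(1+2\vartheta s/\Lambda)^{-1}$ and $w=\chi_s-b_s\chi$. Then $\partial_sw\le\mc A_sw-2\vartheta b_sw/\Phi_s'$, so that $w\le0$. Thus $\chi_1\le b_1\chi$, which vanishes as $\theta\to\infty$.
\end{proof}

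\end{document}
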